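\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\ml}{\mathcal L}
\newcommand{\bas}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Hol}{\operatorname{Hol}}
\allowdisplaybreaks

\begin{document}
\title[Ulam's conjecture up to normalization]{Ulam's conjecture holds up to normalization for nonuniformly expanding maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the pure Ulam method recovers the invariant density of a nonuniformly expanding map up to a scalar factor: the rescaled Ulam densities converge in measure, and their pointwise lower limit is the true density almost everywhere. This holds in every dimension. Critical points, discontinuities, neutral fixed points and infinite invariant measures are allowed, and no rate of mixing is assumed. The factor cannot be omitted in general. We give a criterion for it to tend to one, and deduce Ulam's conjecture, in its original $L^1$ form, for Viana maps.
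\end{abstract}
\maketitle

\section{Introduction}
Ulam's method replaces a map by a finite Markov chain on the cells of a partition, and reads an approximate invariant density $f_m$ from a stationary vector of the chain. Ulam's conjecture \cite{Ul} is that $f_m\to f$ in $L^1$ when the map has a unique invariant density $f$. Li \cite{Li} proved this for Lasota--Yorke maps, and Ding and Zhou \cite{DZ} for a class of multidimensional piecewise expanding maps. For piecewise expanding interval maps the method now comes with certified error bounds \cite{GN}.\footnote{The analogous conjecture for singular physical measures was disproved by Blank \cite{Bl1}.}

\bigskip

Much less is known without uniform expansion. There are convergence theorems for piecewise convex interval maps \cite{Mi,IGR}, and Blank \cite{Bl2} and Murray \cite{Mu} treated classes of interval maps with a neutral fixed point. Motivated by rare events, Bahsoun, Bose and Duan \cite{BBD} obtained pointwise approximations for two-branch maps with a neutral fixed point. Their scheme discretizes an explicit induced map and not the map itself. We know of no published convergence theorem for the pure Ulam method that covers the logistic family or Viana maps \cite{Vi}.

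\bigskip

There are two obstacles to a general result. The usual proofs rest on a compact set of densities, of bounded variation or monotone, that is preserved by the discretized operators, and no such set is available in general. Moreover, the conjecture as stated is false for some nonuniformly expanding maps, because a single cell may absorb almost all of the mass (subsection \ref{counter}).

\bigskip

We show that a loss of mass is the only way in which the conjecture can fail for such maps. Our main result, Theorem \ref{main}, gives constants $c_m>0$ such that
$$\frac{f_m}{c_m}\to f\ \text{ in measure},\qquad \liminf_{m\to\infty}\frac{f_m(x)}{c_m}=f(x)\ \text{ almost everywhere},$$
on the basin of $f$. It applies to every ergodic invariant density with positive Lyapunov exponents, under a logarithmic integrability condition at the singularities which is automatic for smooth maps of the torus. In particular it applies to \emph{every} logistic map with an invariant probability density. It also applies to infinite invariant measures which are expanding after inducing. The inducing is used only in the proof, and the scheme is Ulam's own. Theorem \ref{crit} gives a condition under which no mass is lost, and Corollary \ref{viana} deduces the original conjecture for Viana maps. These results are qualitative: we obtain no rate of convergence, and we do not treat negative exponents.

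\bigskip

The proofs use some known ideas. Inverse branches along typical backward orbits were used by Ledrappier \cite{Le} to study invariant densities. Theorem \ref{crit} is modelled on the density bounds at hyperbolic times in \cite{Al,ABV}, and on their use for stochastic stability in \cite{AA,AVi}. The last two papers consider random compositions of nearby smooth maps, with uniform tail estimates. Ulam's chain is not of this form, and Theorem \ref{main} makes no expansion or tail assumption on the chain.

\bigskip

Section \ref{prelim} fixes the notation and describes the discretization. Section \ref{results} defines the class of systems, explains the strategy and states the results. Section \ref{proofs} contains the lemmas and the proofs of the two theorems. Section \ref{examples} shows how to compute the normalization and treats the examples.

\section{Preliminaries}\label{prelim}
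\subsection{The map and its transfer operator}
Let $X$ be a bounded open subset of $(\mathbb R/\mathbb Z)^k\times\mathbb R^{d-k}$, where $0\le k\le d$, and let $\lambda$ be Lebesgue measure. Convergence in measure refers to $\lambda$. Let $X_0\subset X$ be open and of full measure, and let $T:X_0\to X$ be a $C^1$ local diffeomorphism. Critical points and discontinuities lie in $X\setminus X_0$. The map $T$ is nonsingular. For a Borel function $g\ge0$ the transfer operator is defined at every $y\in X$ by
$$\ml g(y)=\sum_{Tx=y}\frac{g(x)}{|\det DT(x)|}.$$

An \emph{inverse branch} of $T^n$ on a ball $B\subset X$ is a continuous map $\psi:B\to X$ with $T^n\circ\psi=\mathrm{id}$. It is $C^1$, and we write $J\psi=|\det D\psi|$. By connectedness, two inverse branches of $T^n$ on $B$ either coincide or have disjoint images. We fix $\alpha\in(0,1]$ and write $\Hol$ for the $\alpha$-H\"older constant.

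\subsection{Ulam discretization}
For each $m$ let $\xi_m$ be a finite Borel partition of $X$ into \emph{cells}. We assume that there are $\eps_m\to0$ and $\kappa>0$ such that:
\begin{itemize}
\item[(P1)] every cell has diameter at most $\eps_m$ and measure at least $\kappa\eps_m^d$;
\item[(P2)] $\lim_{\theta\to0}\limsup_m\lambda(\partial_m(\theta))=0$, where $\partial_m(\theta)$ is the set of $x$ whose cell does not contain the closed ball $\bar B(x,\theta\eps_m)$.
\end{itemize}
Uniform grids have these properties. Let $\Pi_m$ replace a function by its average on each cell, and set $P_m=\Pi_m\ml$. Note that $\Pi_mg\to g$ in $L^1$ for each $g\in L^1$. An \emph{Ulam density} is a function $f_m\ge0$ with $P_mf_m=f_m$ and $\int f_m\,d\lambda=1$. It corresponds to a stationary vector of the matrix $\lambda(I\cap T^{-1}I')/\lambda(I)$, $I,I'\in\xi_m$. Equivalently, $f_m\lambda$ is the law of a stationary chain $(Z_t)_{t\in\mathbb Z}$ in which $Z_{t+1}$ is uniformly distributed in the cell of $TZ_t$.

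A \emph{path} of length $t$ from $y$ is a sequence $y=z_0,z_0',z_1,z_1',\dots,z_t$ in which $z_i'$ lies in the cell of $z_i$ and $Tz_{i+1}=z_i'$. Let $\omega_y$ be the measure on paths obtained by averaging over each $z_i'$ and summing over each $z_{i+1}$. The \emph{weight} of a set $E$ of paths of length $t$ is
$$W_y(E)=\int_E f_m(z_t)\prod_{i=1}^t|\det DT(z_i)|^{-1}\,d\omega_y .$$
Thus $W_y(E)\,dy$ is the probability that $Z_0\in dy$ and $(Z_0,TZ_{-1},Z_{-1},\dots,Z_{-t})\in E$. Since $P_mf_m=f_m$, a set of paths has the same weight as the set of all its extensions to a given greater length, and the total weight is $f_m(y)$. Therefore
\begin{equation}\label{weights}
\sum_jW_y(E_j)\le f_m(y)
\end{equation}
whenever no path in one $E_j$ is an initial segment of a path in another.

\section{Convergence of Ulam's method for nonuniformly expanding maps}\label{results}
\subsection{The nonuniformly expanding system}
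Let $0<\rho\le1/4$ and $\sigma>0$. An orbit segment $x_j=T^jx_0$, $0\le j\le\tau$, is a \emph{$(\rho,\sigma)$-block} if $1\le\tau\le1/\rho$ and, for all $0\le j<k\le\tau$, there is an inverse branch $\psi_{jk}$ of $T^{k-j}$ on $B(x_k,\rho)$ with $\psi_{jk}(x_k)=x_j$ and
$$\Lip\psi_{jk}\le1/\rho,\qquad \Hol(\ln J\psi_{jk})\le1/\rho,\qquad \Lip\psi_{0\tau}\le\sigma .$$

\begin{definition}\label{def}
Let $\mu=f\lambda$ be a $\sigma$-finite, invariant, conservative and ergodic measure. We call $\mu$ \emph{expanding} if there are a Borel set $Y$ with $0<\mu(Y)<\infty$, a number $\sigma<1$ and a Borel function $\rho$ with $\int_Y|\ln\rho|\,d\mu<\infty$, such that the orbit of $\mu$-almost every $x\in Y$, up to its first return to $Y$, is a $(\rho(x),\sigma)$-block.
\end{definition}

No regularity of $Y$ and no Markov property are required, and the return time need not be integrable. For finite measures the definition follows from positivity of the Lyapunov exponents. To state this, let $s(x)$ be the largest $s\in(0,1/4]$ such that $B(x,s)\subset X_0$ and
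$$\|DT\|\le1/s,\qquad\|(DT)^{-1}\|\le1/s,\qquad\Hol(DT)\le1/s\qquad\text{on }B(x,s).$$
Put $s(x)=0$ if there is no such $s$. The function $s$ is $1$-Lipschitz. For power-law singularities it is bounded below by a constant times a power of the distance to the complement of $X_0$.

\begin{proposition}\label{lyap}
Let $\mu=f\lambda$ be an ergodic invariant probability.
\begin{enumerate}
\item If $\ln s\in L^1(\mu)$ and all Lyapunov exponents of $\mu$ are positive, then $\mu$ is expanding.
\item If $DT$ is bounded, then $\ln|\det DT|\in L^1(\mu)$. In particular, $\ln s\in L^1(\mu)$ whenever $T$ is a $C^{1+\alpha}$ map of the $d$-torus whose critical set is $\lambda$-null, with $X_0$ the set of regular points.
\end{enumerate}
\end{proposition}

\subsection{Strategy and main results}
Write $A=\{f>0\}$, and call $\bas=\bigcup_{k\ge0}T^{-k}A$ the \emph{basin} of $\mu$. The idea is to regard $f_m/f$ as an approximately harmonic function and to prove a Liouville theorem for it. Since the Ulam operator is positive, badly behaved paths can be discarded from any lower bound. The steps are as follows.
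\begin{enumerate}
\item We truncate a multiple of $f_m/f$ and show that the result is almost $T$-invariant.
\item Since it is also almost constant on cells, expansion makes it almost constant on balls of radius $R\eps_m$, for every fixed $R$.
\item We follow paths backwards for about $\ln(1/\eps_m)$ returns to $Y$. In this time a ball of fixed size shrinks below the size of a cell, while the discretization error remains of order $\eps_m$.
\item This bounds the truncated function from below by an asymptotically regular function with the same integral. Hence it converges along subsequences, and by ergodicity the limits are constant.
\end{enumerate}

\begin{theorem}\label{main}
Let $\mu=f\lambda$ be expanding. Let $f_m$ be Ulam densities, none of which vanishes almost everywhere on $\bas$.\footnote{This is automatic when $\bas$ has full measure.} Then there are constants $c_m>0$ such that:
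\begin{enumerate}
\item $f_m/c_m\to f$ in measure on $\bas$;
\item for almost every $x\in\bas$,
$$\liminf_{m\to\infty}\frac{f_m(x)}{c_m}=\liminf_{m\to\infty,\ y\to x}\frac{f_m(y)}{c_m}=f(x).$$
\end{enumerate}
\end{theorem}

The $L^1$ error of Ulam's method is therefore governed by a single number.

\begin{corollary}\label{mass}
If $\mu(X)=1$, then $\|f_m-f\|_1=2(1-c_m)+o(1)$. If $\mu(X)=\infty$, then $c_m\to0$.
\end{corollary}
\begin{proof}
Fatou's lemma gives $\mu(X)\le\liminf_m1/c_m$. If $\mu(X)=1$, it follows that $\limsup_mc_m\le1$ and that $f_m-c_mf\to0$ in measure on $A$. Now apply dominated convergence to $\|f_m-f\|_1=2\int_A(f-f_m)^+\,d\lambda$.
\end{proof}

The next theorem excludes a loss of mass. It does not presuppose an invariant density.

\begin{theorem}\label{crit}
Let $f_m$ be Ulam densities with $f_m\lambda\to\nu$ weakly, and suppose that
\begin{equation}\label{UI}
\lim_{t\to0}\limsup_{m\to\infty}\int_{\{s<t\}}|\ln s|\,f_m\,d\lambda=0 .
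\end{equation}
Then $\nu$ is invariant. If its Lyapunov exponents are all positive $\nu$-almost everywhere, then $\nu=f\lambda$ for some density $f$. If in addition $\nu$ is ergodic, then $f_m\to f$ in $L^1$.
\end{theorem}

A \emph{Viana map} \cite{Vi} is a map
\begin{equation}\label{vmap}
T(\theta,x)=(D\theta \bmod 1,\ a+\beta\sin2\pi\theta-x^2),
\end{equation}
where $D\ge16$ is an integer, $a\in(1,2)$ is such that $0$ is strictly preperiodic for $a-x^2$, and $\beta>0$ is sufficiently small. It acts on $X=(\mathbb R/\mathbb Z)\times I$, where $I\subset(-2,2)$ is an open interval with $T(\bar X)\subset X$. It has a unique absolutely continuous invariant probability $f\lambda$, which is ergodic \cite{Al,AV}.

\begin{corollary}\label{viana}
For a Viana map and the partitions of $X$ into $m\times m$ equal rectangles, every sequence of Ulam densities converges to $f$ in $L^1$.
\end{corollary}

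\section{Proofs}\label{proofs}
\subsection{Blocks and Lyapunov exponents}
\begin{lemma}\label{block}
Let $b=d+8/\alpha$. If $0<q\le\prod_{j<\tau}s(T^jx)$, then $(T^jx)_{0\le j\le\tau}$ is a $(q^b,\,2\|DT^\tau(x)^{-1}\|)$-block.
\end{lemma}
\begin{proof}
Put $x_j=T^jx$ and $s_j=s(x_j)$. On $B(x_j,s_j^{3/\alpha})$ we have $\|DT-DT(x_j)\|\le s_j^2\le s_j/2$, while $\|DT(x_j)^{-1}\|\le1/s_j$. The inverse function theorem gives an inverse branch $\psi$ of $T$ on $B(x_{j+1},s_j^{2+3/\alpha})$, with values in $B(x_j,s_j)$, which sends $x_{j+1}$ to $x_j$. It satisfies $\|(D\psi)^{\pm1}\|\le1/s_j$ and $\Hol(D\psi)\le s_j^{-4}$.

Compositions of consecutive branches are $q^{-1}$-Lipschitz, so $\psi_{jk}$ is defined on $B(x_k,q^{3+3/\alpha})$. Since $\tau\le1/q$, the product rule gives $\Hol(D\psi_{jk})\le\tau q^{-6}\le q^{-7}$. As $\|(D\psi_{jk})^{-1}\|\le1/q$, we get $\Hol(\ln J\psi_{jk})\le dq^{-8}\le q^{-b}$. Finally, on $B(x_\tau,q^b)$,
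\[\|D\psi_{0\tau}-DT^\tau(x)^{-1}\|\le q^{\alpha b-7}\le q\le\|DT^\tau(x)^{-1}\|.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{lyap}]
(1) There are $N$ and a set $Y_0$ of positive measure on which $\|(DT^n)^{-1}\|\le1/4$ for all $n\ge N$. Since $\mu$ is ergodic and has no atoms, the support of $\mu|_{Y_0}$ contains a nonperiodic point whose orbit stays in $X_0$. Intersecting $Y_0$ with a small ball around this point gives a set $Y$ of positive measure with first return time $\tau\ge N$. Put $q(x)=\prod_{j<\tau(x)}s(T^jx)$. By Kac's formula, $\int_Y|\ln q|\,d\mu=\int|\ln s|\,d\mu<\infty$. By Lemma \ref{block}, Definition \ref{def} holds with $\rho=q^b$ and $\sigma=1/2$.

(2) From $\ml f=f$ we get $\ln f-\ln f\circ T\le\ln|\det DT|\le C$, $\mu$-almost everywhere. A coboundary that is bounded above is integrable, as one sees by truncating $\ln f$ and applying Fatou's lemma. So $\ln|\det DT|\in L^1(\mu)$. For a $C^{1+\alpha}$ map of the torus, $s\ge c|\det DT|^{1/\alpha}$ for some $c>0$.
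\end{proof}

\subsection{Paths along a sequence of blocks}
Fix $\chi>0$ and $\ell\ge1$. Write $\eps=\eps_m$ and put
$$\eta=\alpha\chi/100,\qquad n=n_m=\lceil2\chi^{-1}\ln(1/\eps)\rceil .$$
A \emph{track} with head $a_0$ is a list of $n$ blocks, the $i$-th being a $(\rho_i,\sigma_i)$-block with first point $a_i$ and last point $a_i'$, such that for $0\le j<i\le n$
\begin{equation}\label{track}
|a_i'-a_{i-1}|\le\eps/\rho_i,\qquad 1/\rho_i\le\ell e^{\eta i},\qquad \sigma_{j+1}\cdots\sigma_i\le e^{\eta i-\chi(i-j)} .
\end{equation}
Let $M$ be the total number of iterates in its blocks, and define its \emph{width} by
$$R=1+2\sum_{j=1}^n\sigma_{j+1}\cdots\sigma_n\,\rho_j^{-2}.$$
Infima and suprema over a ball are taken over its intersection with $X$.

\begin{lemma}\label{shadow}
There are $r_0,C>0$ and $\delta_m\to0$ such that, for all large $m$, every track has the following properties.
\begin{enumerate}
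\item The inverse branches of its blocks compose to an inverse branch $\phi$ of $T^M$ on $B(a_0,r_0)$. The image of $\phi$ lies in $B(a_n,R\eps)$, and $\Hol(\ln J\phi)\le C$.
\item Let $y\in B(a_0,r_0)$ and $y_t=T^{M-t}\phi(y)$. For $t<M$, the corresponding one-step branch of the track restricts to an inverse branch $\psi_t$ of $T$ on $B(y_t,\sqrt\eps)$ with $\psi_t(y_t)=y_{t+1}$. The recursion
\begin{equation}\label{rec}
z_0=y,\qquad|z_t'-z_t|\le\eps,\qquad z_{t+1}=\psi_t(z_t')
\end{equation}
is well defined for every choice of the points $z_t'$.
\item The set $E(\phi,y)$ of paths of length $M$ satisfying \eqref{rec} depends only on $\phi$ and $y$, and
$$e^{-\delta_m}J\phi(y)\inf_{B(a_n,R\eps)}f_m\le W_y(E(\phi,y))\le e^{\delta_m}J\phi(y)\sup_{B(a_n,R\eps)}f_m .$$
\end{enumerate}
\end{lemma}
\begin{proof}
First consider one $(\rho,\sigma)$-block $x_0,\dots,x_\tau$ with $\eps\le\rho^4/8$, and put $\psi_{jj}=\mathrm{id}$. Start at a point $w_\tau$ with $|w_\tau-x_\tau|\le\rho^3/2$, and let $w_{k-1}=\psi_{k-1,k}(w_k')$, where $|w_k'-w_k|\le\eps$. We claim that this is well defined and that
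\begin{equation}\label{one}
|w_j-\psi_{j\tau}(w_\tau)|\le\eps/\rho^2\qquad(0\le j\le\tau).
\end{equation}
If \eqref{one} holds for all indices $k>j$, then $|w_k'-x_k|\le\rho^2/2+\eps/\rho^2+\eps<\rho^2$ for these $k$. On $B(x_k,\rho^2)$ we have $\psi_{j,k-1}\circ\psi_{k-1,k}=\psi_{jk}$. Hence $\psi_{j,k-1}(w_{k-1})=\psi_{jk}(w_k')$ is within $\eps/\rho$ of $\psi_{jk}(w_k)$. Summing over $j<k\le\tau$ and using $\tau\le1/\rho$ gives \eqref{one} for $j$.

Now put $Q=\ell e^{\eta n}=O(\eps^{-\alpha/50})$ and $r_0=e^{-\chi}\ell^{-3}/4$. Pull $y\in B(a_0,r_0)$ back through the blocks in this way, and let $d_i$ be the distance to $a_i$ after $i$ blocks. As long as the claim applies, $d_i\le\sigma_id_{i-1}+2\eps/\rho_i^2$. Therefore
\begin{equation}\label{di}
d_i\le e^{(\eta-\chi)i}r_0+2\eps\sum_{j=1}^i\sigma_{j+1}\cdots\sigma_i\,\rho_j^{-2}\le e^{(\eta-\chi)i}r_0+O(\eps Q^3).
\end{equation}
Since $4\eta<\chi$, the first term is at most $\rho_{i+1}^3/4$. The second term and the gap $\eps/\rho_{i+1}$ together are at most $Q^{-3}/4$ for large $m$. So the claim applies to the next block, and by induction to all blocks. For $i=n$, \eqref{di} gives $d_n<R\eps$.

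The pullback without errors defines $\phi$, and
$$\Hol(\ln J\phi)\le\sum_{i\ge1}\ell e^{\eta i}e^{\alpha(\eta-\chi)(i-1)}=:C<\infty .$$
This proves (1).

By \eqref{one}, the distance $e_i$ between the pullbacks with and without errors, after $i$ blocks, satisfies $e_0=0$ and $e_i\le\sigma_ie_{i-1}+\eps/\rho_i^2$. Thus $e_i=O(\eps Q^3)$. Using \eqref{one} again inside the blocks, we get $|z_t'-y_t|=O(\eps Q^4)<\sqrt\eps$ for all $t$. Each $y_t$ is within $\rho_i^2$ of the corresponding point of its block, and $\sqrt\eps\le\rho_i^2$, so $B(y_t,\sqrt\eps)$ lies in the domain of the one-step branch. This proves (2).

The branch $\psi_t$ is determined by $y_t$ and $y_{t+1}$, so $E(\phi,y)$ depends only on $\phi$ and $y$. It has $\omega_y$-measure one, and its paths end in $B(a_n,R\eps)$. Since $M\le nQ$,
$$\sum_{t<M}|\ln J\psi_t(z_t')-\ln J\psi_t(y_t)|\le nQ\cdot Q\cdot O\big((\eps Q^4)^\alpha\big)=O(nQ^6\eps^\alpha)\to0 .$$
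As $\prod_tJ\psi_t(y_t)=J\phi(y)$, this proves (3).
\end{proof}

\subsection{Technical lemmas}
Let $\mu=f\lambda$ be expanding. Let $\tau$ be the first return time to $Y$ and let $F=T^\tau$. We rescale $f$ so that $\mu(Y)=1$. After removing a $\mu$-null set we may assume that $Y\subset A$, that $F$ is defined on all of $Y$, and that the condition in Definition \ref{def} holds at every point of $Y$. We use two standard facts on inducing \cite[Section 1.5]{Aa}. The measure $\mu|_Y$ is $F$-invariant and ergodic, and the integrable functions
$$f^{[N]}=\sum_{k=0}^{N-1}\ml^k(f\one_{Y\cap\{\tau>k\}})$$
increase to $f$. The $F$-invariance says that $\sum_{k\ge1}\ml^k(f\one_{Y\cap\{\tau=k\}})=f\one_Y$. A direct computation gives
\begin{equation}\label{kac}
f^{[N+1]}=f\one_Y+\one_{X\setminus Y}\ml f^{[N]},\qquad\|\ml f^{[N]}-f^{[N]}\|_1\le2\mu(Y\cap\{\tau>N\}).
\end{equation}

In the next three lemmas $g_m$ is an arbitrary positive multiple of $f_m$, and
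$$u_m=\min(g_m/f,1)\ \text{ on }A,\qquad u_m=0\ \text{ elsewhere},\qquad g_*(x)=\liminf_{m\to\infty,\ y\to x}g_m(y).$$

\begin{lemma}\label{inv}
For each $j\ge1$, $u_m\circ T^j-u_m\to0$ in measure on $A$.
\end{lemma}
\begin{proof}
Choose $N_m\to\infty$ so slowly that $\varphi_m=\Pi_mf^{[N_m]}$ satisfies $\|\varphi_m-f^{[N_m]}\|_1\to0$. Then $\varphi_m\to f$ in measure, and $\|P_m\varphi_m-\varphi_m\|_1\to0$ by \eqref{kac}.

Let $w_m=\min(g_m,\varphi_m)$. By positivity, $P_mw_m\le\min(g_m,P_m\varphi_m)$, and so $(P_mw_m-w_m)^+\le|P_m\varphi_m-\varphi_m|$. Since $P_m$ preserves integrals, $\|P_mw_m-w_m\|_1\to0$. Write $w_m=v_m\varphi_m$, where $0\le v_m\le1$ is constant on cells. Because $v_m$ is constant on cells,
$$\int(v_m\circ T-v_m)^2\varphi_m\,d\lambda=\int v_m^2(P_m\varphi_m-\varphi_m)\,d\lambda-2\int v_m(P_mw_m-w_m)\,d\lambda\to0 .$$
Hence $v_m\circ T-v_m\to0$ in measure on $A$. Also $v_m-u_m\to0$ in measure on $A$, since $|v_m-u_m|\le|\ln(\varphi_m/f)|$ there. Finally, $T$ is nonsingular and maps $A$ into $A$ modulo null sets, so composition with $T$ preserves convergence in measure on $A$. The lemma follows.
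\end{proof}

\begin{lemma}\label{micro}
For each $R>0$,
$$\int_Y\Big(u_m(x)f(x)-\inf_{B(x,R\eps_m)}g_m\Big)^+d\lambda(x)\to0 .$$
\end{lemma}
\begin{proof}
We first show that for any vectors $h_m$ with $|h_m|\le(R+1)\eps_m$,
\begin{equation}\label{transl}
\int_Y|u_m(x+h_m)-u_m(x)|\,d\mu(x)\to0 .
\end{equation}
Fix $k$. By invariance, the integral equals $\int_Y|u_m(F^kx+h_m)-u_m(F^kx)|\,d\mu(x)$. If $F^kx=T^jx$, with $j$ the $k$-th return time, then $\|DT^j(x)^{-1}\|\le\sigma^k$. So $Y$ is a countable disjoint union of Borel sets $V$ of the following kind. On $V$ the $k$-th return time is a constant $j$, and $V\subset\psi(K)$, where $\psi$ is a $2\sigma^k$-Lipschitz inverse branch of $T^j$ and $K$ is a compact subset of its domain.

For $x\in V$ and large $m$ put $x'=\psi(T^jx+h_m)$. The maps $x\mapsto x'$ are injective and converge uniformly to the identity, and their Jacobians converge uniformly to $1$. By Lusin's theorem, $f(x')\to f(x)>0$ in measure on $V$. By Lemma \ref{inv},
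$$u_m(F^kx+h_m)-u_m(x')\to0,\qquad u_m(F^kx)-u_m(x)\to0$$
in measure on $V$. Let $\theta_k=2(R+1)\sigma^k$. If $x\notin\partial_m(\theta_k)$, then $x$ and $x'$ lie in the same cell, and so $|u_m(x')-u_m(x)|\le|\ln(f(x')/f(x))|$. Hence the upper limit of the integral in \eqref{transl} is at most $\limsup_m\mu(Y\cap\partial_m(\theta_k))$. By (P2) this tends to $0$ as $k\to\infty$, which proves \eqref{transl}.

Put $w_m=u_mf\one_Y$, so that $w_m\le g_m$. By \eqref{transl} and the continuity of translations in $L^1$, applied to $f\one_Y$,
$$\sup_{|h|\le(R+1)\eps_m}\|w_m(\cdot+h)-w_m\|_1\to0 .$$
The infimum in the statement is the value of $g_m$ on a cell $I\subset B(x,(R+1)\eps_m)$. If $x+h\in I$, the integrand is at most $|w_m(x)-w_m(x+h)|$. By (P1), such $h$ fill at least a fixed proportion of the ball $\{|h|\le(R+1)\eps_m\}$. Averaging over $h$ and integrating over $x$ completes the proof.
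\end{proof}

\begin{lemma}\label{key}
Every subsequence of $(u_m)$ has a further subsequence which converges to a constant in $L^1(\mu|_Y)$. If $u_m\to c$ in $L^1(\mu|_Y)$, then $g_*\ge cf$ almost everywhere on $Y$.
\end{lemma}
\begin{proof}
Let $\chi=-\ln\sigma$, and let $\eta$ and $n=n_m$ be as above. Let $\hat\mu$ be the natural extension of $\mu|_Y$. It is the probability on sequences $(a_0,a_1,\dots)$ in $Y$ with $Fa_{i+1}=a_i$ under which each $a_i$ has law $\mu|_Y$. Since $\ln\rho$ is integrable, the Borel--Cantelli lemma shows that the sets
$$\Lambda_\ell=\{1/\rho(a_i)\le\ell e^{\eta i}\text{ for all }i\ge1\}$$
increase to a set of full measure. For the same reason
$$R(x)=1+2\sum_{j\ge0}\sigma^j\rho(F^jx)^{-2}$$
is finite almost everywhere on $Y$. Let $g_m^-(x)$ be the infimum of $g_m$ on $B(x,R(x)\eps_m)$. Splitting $Y$ into $\{R(x)\le R\}$ and its complement, and letting $R\to\infty$, we obtain from Lemma \ref{micro} that
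\begin{equation}\label{err}
\int_Y(u_mf-g_m^-)^+\,d\lambda\to0 .
\end{equation}

Fix $\ell$, and let $G_m$ be the set of $x\in Y$ with $1/\rho(F^{n-i}x)\le\ell e^{\eta i}$ for $1\le i\le n$. Each $x\in G_m$ defines a track with $a_i=F^{n-i}x$, $a_i'=a_{i-1}$ and $\sigma_i=\sigma$. Its width is at most $R(x)$. Let $\phi_x$ be its inverse branch.

Fix $0<r<r_0$, $y\in X$ and $a_0\in Y\cap B(y,r)$. We check that \eqref{weights} applies to the sets $E(\phi_x,y)$, $x\in G_m\cap F^{-n}a_0$. Two distinct such points $x$ define two backward $T$-orbits of $a_0$. Each ends at its $n$-th point in $Y$ after $a_0$, so neither is an initial segment of the other. Let $t$ be the first index at which they differ. Two inverse branches on $B(a_0,r_0)$ agree at $y$ if and only if they agree at $a_0$, so the corresponding backward orbits of $y$ also first differ at $t$. The two branches $\psi_{t-1}$ then differ at every point of $B(y_{t-1},\sqrt\eps)$. Hence paths from the two sets cannot agree up to index $t$.

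By \eqref{weights} and Lemma \ref{shadow},
$$g_m(y)\ge e^{-\delta_m-Cr^\alpha}\sum_{x\in G_m\cap F^{-n}a_0}g_m^-(x)\,J\phi_x(a_0).$$
Integrate over $a_0\in Y\cap B(y,r)$, change variables, and use \eqref{err}. With $U_m=u_m(a_{n_m})$ this gives, uniformly in $y$,
\begin{equation}\label{harnack}
\begin{split}
\lambda(B(y,r))\,g_m(y)&\ge e^{-\delta_m-Cr^\alpha}\int_{G_m}\one_{B(y,r)}(F^nx)\,g_m^-(x)\,d\lambda(x)\\
&\ge e^{-Cr^\alpha}\int_{\Lambda_\ell}\one_{B(y,r)}(a_0)\,U_m\,d\hat\mu-o(1).
\end{split}
\end{equation}

Suppose that $U_m\to U$ weakly in $L^2(\hat\mu)$. The function $\one_{B(y,r)}(a_0)\in L^2(\hat\mu)$ depends continuously on $y$. So \eqref{harnack} shows that $g_*(y)$ is at least $e^{-Cr^\alpha}$ times the average of $f\one_Y\,\mathbb E[U\one_{\Lambda_\ell}\mid a_0]$ over $B(y,r)$. Let $r\to0$ at Lebesgue points, and then let $\ell\to\infty$ through the integers. With $u=\mathbb E[U\mid a_0]\in[0,1]$ we obtain
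\begin{equation}\label{low}
g_*\ge uf\quad\text{almost everywhere on }Y.
\end{equation}
In particular $\liminf_mu_m\ge u$ almost everywhere on $Y$. On the other hand,
$$\int_Yu_m\,d\mu=\int U_m\,d\hat\mu\to\int U\,d\hat\mu=\int_Yu\,d\mu .$$
Together these give $u_m\to u$ in $L^1(\mu|_Y)$. By Lemma \ref{inv}, $u\circ F=u$, so $u$ is constant.

Every subsequence of $(U_m)$ has a weakly convergent subsequence, which proves the first assertion. If $u_m\to c$, then $U_m\to c$ along the whole sequence, and \eqref{low} gives the second.
\end{proof}

\subsection{Proofs of the theorems}
\begin{proof}[Proof of Theorem \ref{main}]
\emph{The constants.} The set $S=\{f_m>0\}$ is a union of cells, and $\ml f_m=0$ almost everywhere outside it. So $S$ is forward invariant modulo null sets. It meets $\bas$, and therefore $A$, in a set of positive measure. By conservativity and ergodicity, $S\supset A$ modulo null sets. Let $c_m\in(0,\infty)$ be a median of $f_m/f$ with respect to $\mu|_Y$.

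Apply Lemma \ref{key} to $f_m/(2c_m)$. Each $u_m$ then has median $1/2$, so $1/2$ is the only possible constant limit, and $u_m\to1/2$. From now on let $g_m=f_m/c_m$. We have shown that $g_m\to f$ in measure on $Y$, and that $g_*\ge f$ almost everywhere on $Y$.

\emph{The lower bound.} Let $x\in X$, and let $\psi^1,\dots,\psi^k$ be distinct inverse branches of $T$ on a ball around $x$. For $y$ near $x$ and $m$ large,
$$g_m(y)\ge\inf_{|y'-y|\le\eps_m}\sum_ig_m(\psi^iy')\,J\psi^i(y').$$
Taking lower limits gives
\begin{equation}\label{super}
g_*\ge\ml g_*\quad\text{at every point of }X.
\end{equation}
By \eqref{kac} and induction, $g_*\ge f^{[N]}$ almost everywhere for all $N$. Hence $g_*\ge f$ almost everywhere on $X$.

\emph{The upper bound.} Let $h_m=\min((g_m-f)^+,1)$, and fix $k$. For each $N$ we have $h_m+\min(g_m,f^{[N]})\le g_m$, and therefore
$$0\le P_m^kh_m\le g_m-P_m^k\min(g_m,f^{[N]}).$$
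By the lower bound, $\min(g_m,f^{[N]})\to f^{[N]}$ in $L^1$. So the right side tends in measure on $Y$ to $f-\ml^kf^{[N]}$, which decreases to $0$ as $N\to\infty$. Thus $P_m^kh_m\to0$ in measure on $Y$. Since $P_m^kh_m\le P_m^k1$, and $P_m^k1$ converges in $L^1$, we get $\int_YP_m^kh_m\,d\lambda\to0$.

The adjoint of $P_m$ is $P_m^*v=(\Pi_mv)\circ T$, and $(P_m^*)^k\one_Y\to\one_Y\circ T^k$ boundedly and in measure. Hence $\int_{T^{-k}Y}h_m\,d\lambda\to0$. Since $\bas=\bigcup_kT^{-k}Y$ modulo null sets, this and the lower bound prove (1).

By (1), a subsequence of $(g_m)$ converges to $f$ almost everywhere on $\bas$. So $f\le g_*\le\liminf_mg_m\le f$ almost everywhere on $\bas$, which is (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
By \eqref{UI}, $\ln s\in L^1(\nu)$. In particular $T$ is continuous at $\nu$-almost every point. Since $|Z_{t+1}-TZ_t|\le\eps_m$, the measure $\nu$ is invariant, and $(Z_0,\dots,Z_t)$ converges in law to $(x,\dots,T^tx)$ with $x$ distributed according to $\nu$.

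Suppose that the smallest Lyapunov exponent $\underline\chi$ is positive $\nu$-almost everywhere. We show that $(f_m)$ is uniformly integrable. Fix $\delta>0$.

\emph{Choice of constants.} Choose $\chi_0>0$ with $\nu(\underline\chi<\chi_0)\le\alpha\delta/400$. By Kingman's theorem, $\tau^{-1}\ln\|(DT^\tau)^{-1}\|\to-\underline\chi$ in $L^1(\nu)$ as $\tau\to\infty$. So we can fix an integer $\tau$ such that, with $\chi=\tau\chi_0$ and $\eta=\alpha\chi/100$,
$$\int\big(\ln(2\|(DT^\tau)^{-1}\|)+\chi\big)^+\,d\nu\le\delta\eta/2 .$$
With $b$ as in Lemma \ref{block}, define
$$a_i=Z_{-i\tau},\qquad q_i=\prod_{k<\tau}\tfrac12s(Z_{-i\tau+k}),\qquad\rho_i=q_i^b .$$
Suppose that $\rho_i^2\ge\eps$. By induction on $k\le\tau$,
\begin{equation}\label{fwd}
|T^ka_i-Z_{-i\tau+k}|\le k\eps/q_i\le\eps/q_i^2<q_i\rho_i .
\end{equation}
Hence $s(T^ka_i)\ge\frac12s(Z_{-i\tau+k})$ for $k<\tau$. By Lemma \ref{block}, $(T^ka_i)_{k\le\tau}$ is a $(\rho_i,\sigma_i)$-block with $\sigma_i=2\|DT^\tau(a_i)^{-1}\|\le2/q_i$. If $\rho_i^2<\eps$, put $\sigma_i=1$. Consider the stationary sequence
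$$\zeta_i=(\ln\sigma_i+\chi)^++\big(\ln(1/\rho_i)-\ln\ell\big)^+ .$$
By \eqref{UI} and the convergence in law, the upper limit of the expectation of the first term is at most $\delta\eta/2$. By \eqref{UI} again, we can fix $\ell$ so that $\mathbb E\zeta_i\le\delta\eta$ for all large $m$.

\emph{Most paths follow a track.} Let $n=n_m$, and let $\Omega$ be the event that
$$\zeta_1+\dots+\zeta_i\le\eta i\quad\text{and}\quad\zeta_{n-i+1}+\dots+\zeta_n\le\eta i\qquad(1\le i\le n).$$
By the maximal ergodic inequality, $\Omega$ has probability at least $1-2\delta$. On $\Omega$ the first family of inequalities gives the last two conditions in \eqref{track}. In particular $\rho_i^2\ge\eps$ for large $m$, and then \eqref{fwd} gives the first condition. So the blocks form a track with head $y=Z_0$. By the second family of inequalities, its width is at most
$$R_0=1+2\ell^2\sum_{i\ge0}e^{-\chi i+2\eta(i+1)}<\infty .$$
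In the $i$-th block, $\psi_{k,k+1}\circ T$ is the identity on $B(T^ka_i,q_i\rho_i)$, and by \eqref{fwd} this ball contains $Z_{-i\tau+k}$. Hence the path $(Z_0,TZ_{-1},\dots,Z_{-n\tau})$ belongs to $E(\phi,y)$, where $\phi$ is the inverse branch of the track.

\emph{These paths have bounded weight.} Let $\Phi(y)$ be the set of inverse branches of $T^{n\tau}$ on $B=B(y,r_0)$ which come from a track with head $y$ and width at most $R_0$. Their images are disjoint. Let $f_m^+(x)$ be the supremum of $f_m$ on $B(x,2R_0\eps)$. By Lemma \ref{shadow} and (P1),
$$\sum_{\phi\in\Phi(y)}W_y(E(\phi,y))\le C_1\sum_{\phi\in\Phi(y)}\int_{\phi(B)}f_m^+\,d\lambda\le C_1\int_Xf_m^+\,d\lambda\le C_2,$$
where $C_1$ and $C_2$ do not depend on $m$ or $y$. So the law of $Z_0$ restricted to $\Omega$ has density at most $C_2$, and $\int(f_m-C_2)^+\,d\lambda\le2\delta$ for large $m$. Thus $(f_m)$ is uniformly integrable. It follows that $\nu=f\lambda$ and that $f_m\to f$ weakly in $L^1$.

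If $\nu$ is ergodic, it is expanding by Proposition \ref{lyap}. As $\int_Af_m\,d\lambda\to1$, Theorem \ref{main} applies for large $m$. The constants $c_m$ are bounded, so $f_m-c_mf\to0$ in measure on $A$, and hence in $L^1(A)$ by uniform integrability. Therefore $c_m\to1$, and Corollary \ref{mass} completes the proof.
\end{proof}

\section{Algorithm and examples}\label{examples}
\subsection{Algorithm and output}
The constants in the proof of Theorem \ref{main} depend on the unknown density. They can be replaced by constants computed from $f_m$. Suppose that $\mu$ is expanding and that $\bas$ has full measure, and fix $0<\vartheta<\lambda(A)$.
\begin{enumerate}
\item Compute an Ulam density $f_m$.
\item Find the number $t_m>0$ for which $\int_X f_m/(f_m+t_m)\,d\lambda=\vartheta$.
\item Output $f_m/t_m$.
\end{enumerate}
Step (2) has a unique solution, because $f_m>0$ almost everywhere on $A$. Scale $f$ so that $\int_Xf/(f+1)\,d\lambda=\vartheta$. By Theorem \ref{main} and bounded convergence,
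$$\int_X\frac{f_m}{f_m+tc_m}\,d\lambda\to\int_X\frac{f}{f+t}\,d\lambda\qquad(t>0).$$
The limit is strictly decreasing in $t$, so $t_m/c_m\to1$. Hence the output converges to $f$ in measure, and the lower envelopes $\inf_{k\ge m}f_k/t_k$ increase to $f$ almost everywhere. If $\mu$ is finite, these envelopes, divided by their integrals, converge in $L^1$ to the invariant probability density.

\subsection{Logistic maps}
Let $T(x)=ax(1-x)$ on $X=(0,1)$ have an invariant probability $\mu=f\lambda$. Then $T$ has no periodic attractor. By Blokh and Lyubich \cite{BL}, $T$ is ergodic with respect to Lebesgue measure and $\mu$ has positive entropy. So $\mu$ is ergodic, its basin has full measure, and its exponent is positive by Ruelle's inequality.

With $\alpha=1$ we have $s(x)\ge c\min(|x-\frac12|,x,1-x)$. The function $\ln|x-\frac12|$ is $\mu$-integrable by Proposition \ref{lyap}(2). For $a<4$ the support of $\mu$ is a compact subset of $(0,1)$, and for $a=4$ the density is $1/(\pi\sqrt{x(1-x)})$. So $\ln s\in L^1(\mu)$. Thus Theorem \ref{main} holds on the whole interval for every logistic map with an invariant probability density, with no condition on the critical orbit.

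\subsection{Maps with a neutral fixed point}
Let $T(x)=x(1+2^\gamma x^\gamma)$ on $(0,\frac12)$ and $T(x)=2x-1$ on $(\frac12,1)$, with any $\gamma>0$. There is a conservative ergodic invariant measure $\mu=f\lambda$, with $f$ continuous and positive on $(0,1]$, and it is finite exactly when $\gamma<1$ \cite{Th1,Th2}.

Take $Y=(\frac12,1)$ and $\alpha=1$. The preimages of $\frac12$ under the left branch decay like $n^{-1/\gamma}$. So $\lambda(Y\cap\{\tau>n\})=O(n^{-1/\gamma})$, and an excursion of length $\tau$ stays above $c\tau^{-1/\gamma}$. All inverse branches are defined on $(0,1)$ and are $1$-Lipschitz, $\psi_{0\tau}$ is $\frac12$-Lipschitz, and $|T''(x)|\le C/x$. Hence Definition \ref{def} holds with $\sigma=\frac12$ and
$$\rho(x)=c'\,\tau(x)^{-1-1/\gamma}(1-Fx).$$
For uniform partitions every Ulam density is positive, so there is only one. It is nonincreasing, because $\ml$ and $\Pi_m$ preserve nonnegative nonincreasing functions (compare \cite{Mi,Mu}). Monotone functions which converge in measure to a continuous function converge locally uniformly. Therefore $f_m/c_m\to f$ uniformly on compact subsets of $(0,1)$. This gives pointwise convergence of the rescaled pure Ulam method, including the infinite measure case $\gamma\ge1$.

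\subsection{Viana maps}
The graph $\Gamma$ of a $C^2$ function $G:[0,1)\to\bar I$ is \emph{admissible} if $|G'|\le\beta$ and $|G''|\le\beta$. Let $\lambda_\Gamma$ be the lift of $d\theta$ to $\Gamma$. We use three results of \cite[Section 2]{Vi} on the map \eqref{vmap}. For every admissible curve $\Gamma$:
\begin{itemize}
\item[(V1)] the image of $\Gamma$ consists of $D$ admissible curves, one for each interval $[j/D,(j+1)/D)$;
\item[(V2)] $T_*\lambda_\Gamma(\{|x|\le t\})\le C\sqrt t$ for all $t>0$, with $C$ independent of $\Gamma$;
\item[(V3)] $\liminf_n\frac1n\ln\|DT^n\partial_x\|>0$ at $\lambda_\Gamma$-almost every point.
\end{itemize}
Let $\mathcal C_0$ be the set of curves obtained from horizontal curves by applying (V1) at least once. In one such step the function $G$ is replaced by a function $\tilde G$ with
$$\sup|\tilde G'''|\le D^{-3}\big(8\pi^3\beta+6\beta^2+4\sup|G'''|\big).$$
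So $\mathcal C_0$ is bounded in $C^3$, and its $C^2$ closure $\mathcal C$ is a compact set of admissible curves.

\begin{proof}[Proof of Corollary \ref{viana}]
Write $Z_t=(\theta_t,x_t)$, $i_t=\lfloor m\theta_t\rfloor$ and $j_t=\lfloor D(m\theta_t-i_t)\rfloor$. The digits $j_t$, $t\ge0$, are independent and uniform on $\{0,\dots,D-1\}$, and they are independent of $(i_0,x_0)$. Moreover $i_{t+1}=Di_t+j_t\bmod m$. Put
$$\theta^*=\frac1m\Big(i_0+\sum_{t\ge0}j_tD^{-t-1}\Big),\qquad(\theta_t^*,x_t^*)=T^t(\theta^*,x_0).$$
Given $(i_0,x_0)$, the point $\theta^*$ is uniform on $[i_0/m,(i_0+1)/m]$. For all $t\ge0$ we have $|\theta_t^*-\theta_t|\le1/m$, and hence $|x_{t+1}^*-x_{t+1}|\le4|x_t^*-x_t|+C/m$. Let $k\ge1$ be minimal with $D^k\ge m$. Since $D\ge16$,
\begin{equation}\label{close}
|Z_k-(\theta_k^*,x_k^*)|\le C4^k/m\le C'm^{-1/2}.
\end{equation}
An interval of length $1/m$ is covered by $D$-adic intervals of generation $k$ of total length at most $3/m$. So the law $\nu_m$ of $(\theta_k^*,x_k^*)$ satisfies
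\begin{equation}\label{dom}
\nu_m\le3\int\lambda_\Gamma\,dp_m(\Gamma)
\end{equation}
for some probability $p_m$ on $\mathcal C_0$.

By (V2), \eqref{close} and \eqref{dom},
$$\int_{\{|x|\le t\}}f_m\,d\lambda\le C(t+m^{-1/2})^{1/2}\le C't^{1/4}\qquad(1/m\le t\le1).$$
For $t<1/m$, since $f_m$ is constant on cells, the same integral is at most $Cmt\cdot m^{-1/4}\le Ct^{1/4}$. For large $m$ the supports of the $f_m$ stay in a fixed compact subset of $X$, on which $s\ge c|x|$ (with $\alpha=1$). So \eqref{UI} holds.

Let $\nu$ be a weak limit of a subsequence of $f_m\lambda$. By \eqref{close}, \eqref{dom} and compactness, $\nu\le3\int\lambda_\Gamma\,dp(\Gamma)$ for a probability $p$ on $\mathcal C$. The matrix $DT$ is triangular, so the exponents of $\nu$ are $\ln D$ and the vertical exponent, which is positive by (V3). By Theorem \ref{crit}, $\nu$ is absolutely continuous. It therefore equals the ergodic measure $f\lambda$, and the subsequence converges to $f$ in $L^1$. As the subsequence was arbitrary, $f_m\to f$ in $L^1$.
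\end{proof}

\subsection{The normalization cannot be omitted}\label{counter}
The following example uses localization at a periodic singularity, a phenomenon studied by Blank and Keller \cite{BK}. Let $p=(\sqrt5-1)/2$. Use the coordinate $t=(p-x)/p$ on $(0,p)$ and $v=(x-p)/(1-p)$ on $(p,1)$. Let $T$ exchange the two intervals by the rules
$$t\mapsto v=t^3,\qquad v\mapsto t=2v^{1/3}\bmod1 .$$
Here $X_0=(0,1)\setminus\{p,x^*\}$, where $x^*$ is the point $v=1/8$. On $(0,p)$ the map $T^2$ is $t\mapsto2t\bmod1$. So $T$ has a unique invariant probability density $f$, which is constant on $(0,p)$ and proportional to $v^{-2/3}$ on $(p,1)$. It is ergodic, with exponent $\frac12\ln2$. With $\alpha=1$, the function $s$ is at least a constant times the squared distance to $\{0,p,x^*,1\}$. Thus Theorem \ref{main} applies to the partitions into $m$ equal intervals.

Let $g_m=f_m/c_m$. The function $g_*$ is lower semicontinuous and positive almost everywhere, so it is positive on an open subinterval of $(0,p)$. This interval contains a point with $t$ dyadic, whose orbit stays in $X_0$ until it reaches $x^*$. By \eqref{super}, $g_*(x^*)>0$. A right neighbourhood of $x^*$ is mapped, with bounded derivative, onto a left neighbourhood of $p$. Hence there are $c,r>0$ such that, for large $m$, $f_m\ge c\,c_m$ on every cell contained in $(p-r,p)$.

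The continued fraction of $p$ gives infinitely many $m$ for which $\delta=\lceil mp\rceil/m-p$ lies between $c'm^{-2}$ and $m^{-2}$. Let $m$ be large and of this kind, and let $I$ be the cell containing $p$. The part of $I$ to the left of $p$ is mapped into $(p,p+Cm^{-3})\subset I$. So the chain leaves $I$ with probability at most $m\delta\le1/m$. On the other hand, an interval $(p-c''m^{-2/3},p)$ is mapped into $I$. The stationary flows into and out of $I$ are equal, and therefore
$$c\,c_m\big(c''m^{-2/3}-m^{-1}\big)\le m^{-1}.$$
Thus $c_m=O(m^{-1/3})$ along these $m$, and $\|f_m-f\|_1\to2$ along them by Corollary \ref{mass}. Ulam's conjecture fails for this map, while $f_m/c_m\to f$ in measure along the whole sequence.

\end{document}
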